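\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\av}[1]{\big\langle #1 \big\rangle}

\begin{document}

\title[Volume and total curvature]{Volume and total curvature of embedded minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a closed embedded minimal hypersurface $\Sigma$ in a closed manifold of positive Ricci curvature satisfies $|\Sigma|^{1+a} \leq K \int_\Sigma (1+|A|^2)$, where $a>0$ depends only on the dimension. For surfaces, this improves the area bound of Choi and Wang by a power of the genus.
\end{abstract}
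\maketitle

\section{Introduction}

By theorems of Almgren \cite{Almgren} and Brendle \cite{Brendle1}, an embedded minimal surface in $S^3$ of genus at most $1$ is an equator or a Clifford torus. Brendle \cite{Brendle2} went on to classify the Alexandrov immersed minimal tori, which can have arbitrarily large area. No classification is known in higher genus. There, the main quantitative consequence of embeddedness is the eigenvalue estimate of Choi and Wang \cite{Choi-Wang}. Combined with \cite{Yang-Yau}, it bounds the area by a linear function of the genus in any closed three-manifold of positive Ricci curvature, and this bound underlies the compactness theorem of Choi and Schoen \cite{Choi-Schoen}. In this paper, we prove a stronger inequality which holds in every dimension.

\begin{theorem}
\label{main}
For each $n \geq 2$ there is a number $a=a(n)>0$ with the following property. Let $M$ be a closed Riemannian manifold of dimension $n+1$ with positive Ricci curvature. Then every smooth, closed, embedded minimal hypersurface $\Sigma \subset M$ satisfies
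\[|\Sigma|^{1+a} \leq K \int_\Sigma (1+|A|^2).\]
Here $|\Sigma|$ is the volume of $\Sigma$, $A$ is its second fundamental form, and $K$ depends only on $M$.
\end{theorem}

Thus the volume is bounded by a power of the \emph{mean value} of $1+|A|^2$. The closest earlier estimate in higher dimensions is due to Duncan, Sire, and Spruck \cite{Duncan-Sire-Spruck}, who bound the volume in terms of the maximum of $|A|$ when $M$ is a round sphere. For $n=2$, Theorem \ref{main} lowers the exponent in the bound of Choi and Wang:

\begin{theorem}
\label{genus}
There is a universal number $\theta<1$ with the following property. If $M$ is a closed three-manifold with positive Ricci curvature, then every closed embedded minimal surface $\Sigma \subset M$ of genus $g$ satisfies $|\Sigma| \leq K \, (1+g)^\theta$, where $K$ depends only on $M$.
\end{theorem}

Both theorems fail for Alexandrov immersions, as covers of the Clifford torus show. Lawson's surfaces \cite{Lawson} force $\theta \geq \frac{1}{2}$ (see Section \ref{applications}). Our proof gives a value of $\theta$ close to $1$, and we do not know whether $\theta=\frac{1}{2}$ is admissible.

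The estimate behind Theorem \ref{main} does not require a curvature assumption. Colding and Minicozzi \cite{Colding-Minicozzi} showed that embedded minimal surfaces of bounded genus degenerate to laminations. A weak form of this conclusion survives in all dimensions, even if the curvature per unit volume grows polynomially:

\begin{theorem}
\label{limit}
Let $M$ be any closed Riemannian manifold of dimension $n+1$. Let $\Sigma_j \subset M$ be smooth, closed, embedded minimal hypersurfaces such that $|\Sigma_j|^{-1-a} \int_{\Sigma_j} |A|^2$ is bounded, where $a=a(n)$. Then every limit of the varifolds $\Sigma_j/|\Sigma_j|$ is concentrated on a measurable field of hyperplanes. In particular, the $\Sigma_j$ do not equidistribute in the Grassmann bundle.
\end{theorem}

We prove Theorem \ref{main} in Section \ref{proof}. We average the tangent planes of $\Sigma$ against a Gaussian of variance $t$ and follow the tilt excess as $t$ increases, weighted by the $a$-th power of the number of nearby sheets. The Ricci curvature dissipates this quantity whenever the number of sheets grows. Embeddedness is used only as $t \to 0$, where it makes the initial value comparable to $\int_\Sigma |A|^2$.

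Several ingredients have well-known models. The Gaussian averages are those of Huisken \cite{Huisken}, and we differentiate them as in Eldan's stochastic localization \cite{Eldan}. The tensor $b$ below is an average of Hutchinson's generalized second fundamental form \cite{Hutchinson}. Lemma \ref{identity} is a weighted Bochner formula, related to Tartar's quadratic inequality for divergence-free tensors \cite{Tartar}. The small exponent arises as in hole filling \cite{Widman}.

\section{Proof of Theorem \ref{main}}

\label{proof}

Until the last step, $M$ is an arbitrary closed manifold. Let $\kappa$ be the minimum of its Ricci curvature, with positive and negative parts $\kappa_\pm$. Let $0<a \leq \frac{1}{4}$, $q=1+a$, and $0<t \leq T$, where $T$ is small depending on $M$. The symbol $\lesssim$ hides a constant depending only on $n$. Constants called $C_\varepsilon$ may also depend on $\varepsilon$, and constants called $K$ may depend on $M$. None of them depends on $\Sigma$, $T$, or $a$. A dot denotes contraction of tensors.

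Fix $r_0>0$ smaller than half the injectivity radius. Let $\chi$ be a smooth function with $0 \leq \chi' \leq 1$ such that $\chi(r)=r$ for $r \leq r_0$ and $\chi$ is constant for $r \geq 2r_0$. For $p \in M$ and $y \in \Sigma$, we put
\[\varphi = \tfrac{1}{2} \, \chi(d(p,y))^2, \qquad k_t = t^{-\frac{n+1}{2}} \, e^{-\varphi/t}, \qquad \rho(p,t) = \int_\Sigma k_t(p,y) \, dy.\]
Let $D=\sqrt{t} \, \nabla$, acting in the variable $p$, and let $\xi = D\log k_t$. Then $|\xi|^2 \leq 2\varphi/t$, and $\sqrt{t} \, \xi = \exp_p^{-1}(y)$ if $d(p,y) \leq r_0$. We write
\[\bar{f} = \E f = \rho^{-1} \int_\Sigma k_t \, f \, dy, \qquad \tilde{f} = f-\bar{f}.\]
If $d(p,y) \leq r_0$, we identify $T_yM$ with $T_pM$ by parallel transport. Elsewhere we use finitely many locally defined smooth isometries $T_yM \to T_pM$, and $\E$ includes an average over them with respect to a fixed partition of unity on $M \times M$. The unit normal $\nu(y)$, which is needed only up to sign, then determines
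\[S = \nu \otimes \nu, \qquad P = I-S, \qquad N = S\xi.\]

We will work with the following functions of $(p,t)$:
\begin{align*}
m &= \E\xi = D\log\rho, & H &= Dm, & v &= \E|\tilde{S}|^2 = 1-|\bar{S}|^2, \\
b &= \E[P\xi \otimes S], & h &= \E[\tilde{N} \otimes \tilde{S}], & \delta &= \E|\tilde{N}|^2.
\end{align*}
For a vector $w$, let $b(w)_{jk} = w_i \, b_{ijk}$. We also set
\[Q = \tilde{S}-b(P\xi), \qquad X = \E|Q|^2, \qquad x = |m| \, |b|.\]
Here $v$ is the tilt excess at scale $\sqrt{t}$, and $X$ is the part of it that is not accounted for by the averaged curvature $b$. The function $\delta$ equals $0$ for a single hyperplane and $1$ for a uniform stack of parallel hyperplanes.

We write $O(f)$ for a quantity bounded by $K f \, \E[(1+\varphi/t)^l]$, where $l$ is an absolute constant. By H\"older's inequality, $O(f_1) \, O(f_2) = O(f_1f_2)$. Finally, let $L = t \, \partial_t - \frac{t}{2} \Delta - m \cdot D$.

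\begin{lemma}
\label{basic}
Let $u$ be a polynomial in $\xi$ of degree at most $3$ whose coefficients are $O(1)$. Up to errors $O(t)$, we have
\begin{gather}
\E[u \, P\xi] = \E[P \, \nabla_\xi u], \label{stein} \\
\rho^{-1} D(\rho\bar{S}) = b+\E[N \otimes S], \qquad D\bar{S} = \E[\tilde{\xi} \otimes \tilde{S}] = b+h, \label{DS} \\
D_l b_{ijk} = \E[\tilde{\xi}_l \, (P\xi)_i \, S_{jk}] - \E[P_{il} \, S_{jk}], \qquad H = \E[\tilde{\xi} \otimes \tilde{\xi}]-I. \label{Db}
\end{gather}
Moreover,
\begin{equation}
\label{heat}
(t \, \partial_t - \tfrac{t}{2} \Delta)\rho = O(t) \, \rho, \qquad L\bar{S} = O(t\sqrt{v}+t^{3/2}), \qquad Lb = \tfrac{1}{2} \, b+O(t).
\end{equation}
\end{lemma}

\textbf{Proof.}
If $d(p,y) \geq r_0$, then $\varphi/t \geq r_0^2/(2t)$. Such pairs therefore contribute $O(t^2)$ to each formula, and we may assume $d(p,y) \leq r_0$. If a vector field $V$ is parallel along the geodesics issuing from some point, then at $\exp(w)$ we have
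\begin{equation}
\label{transport}
|\nabla_z V - \tfrac{1}{2} \Rm(w,z)V| \leq K \, |w|^2 \, |z| \, |V|, \qquad |\Delta V| \leq K \, |w| \, |V|.
\end{equation}
Hence $|DS| \leq Kt \, |\xi|$, $\xi \cdot DS=0$, and $t \, |\Delta S| \leq Kt^{3/2} \, |\xi|$. We also have $|D\xi+I| \leq Kt \, |\xi|^2$, $t \, |\Delta\xi| \leq Kt \, |\xi|$, and
\[Dk_t = k_t \, \xi = -\sqrt{t} \, \nabla_y k_t, \qquad |\sqrt{t} \, \nabla_y \xi-I| \leq Kt \, |\xi|^2.\]
Since $\Sigma$ is minimal, $\int_\Sigma \operatorname{div}_\Sigma(k_t \, u \, V)=0$. Choosing $V$ parallel along the geodesics issuing from $p$ gives \eqref{stein}. In particular, $\E[P\xi]=O(t)$. Differentiation under the integral sign now gives \eqref{DS} and \eqref{Db}.

Next, $(t \, \partial_t-\frac{t}{2}\Delta)k_t = \omega \, k_t$, where $\omega=\frac{1}{2}(\Delta\varphi-n-1)$ satisfies $|\omega| \leq Kt \, |\xi|^2$. This gives the formula for $\rho$, as well as $L\bar{S} = \E[\omega\tilde{S}]+O(t^{3/2})$. The formula for $b$ follows in the same way, because $t \, \partial_t\xi-\xi \cdot D\xi$ equals $\frac{1}{2}\xi$ up to an error $Kt \, |\xi|^3$. \\

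Let us record some consequences. By \eqref{stein}, we have $m=\bar{N}$, $\E[P\xi \otimes \xi]=\bar{P}$, and $\E|P\xi|^2=n$ up to $O(t)$. With the same error, $S$ may be replaced by $\tilde{S}$ in the definition of $b$ and in \eqref{Db}. Therefore
\begin{equation}
\label{size}
|b|+\sqrt{X} \lesssim \sqrt{v}+O(t), \qquad v \lesssim X+(1+O(t)) \, |b|^2.
\end{equation}
Let $\Gamma=\E[P\xi \otimes N]$. Contracting $l$ with $k$ in \eqref{Db} shows that $|\Gamma| \lesssim x+|Db|+O(t)$. Up to $O(t)$, we have
\begin{equation}
\label{hessian}
H = \E[\tilde{N} \otimes \tilde{N}]-\bar{S}+\Gamma^T, \qquad \tr H=\delta-1, \qquad H \geq -I.
\end{equation}

Let $\lambda_0 \geq \dots \geq \lambda_n \geq 0$ be the eigenvalues of $\bar{S}$, let $\sigma_j$ be their elementary symmetric functions, and let $e$ be a unit eigenvector for $\lambda_0$. Then $\sigma_1=1$, $v=2\sigma_2 \leq 1$, and $\lambda_0 \geq 1-v$. Put
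\[\Pi=\E[\tilde{S}^2]=\bar{S}-\bar{S}^2, \qquad W=\tfrac{v}{2} \, I-\Pi.\]
The $i$-th eigenvalue of $W$ is the second symmetric function of the $\lambda_j$ with $j \neq i$. Hence $W \geq 0$ and $W \cdot \bar{S}=3\sigma_3$. The vector $(\tr h)_k=h_{iik}$ equals $\E[\tilde{S}\tilde{N}]=\bar{P}\bar{N}$. Since $\Pi \leq \frac{v}{2}I$, the Cauchy--Schwarz inequality yields
\begin{equation}
\label{h}
|h|^2 \leq \delta v, \qquad |\tr h|^2 \leq \tfrac{1}{2} \, \delta v, \qquad \bar{P}m=\tr h+O(t).
\end{equation}
As $\lambda_1 \leq \frac{1}{2}$, it follows that
\begin{equation}
\label{m}
|m-(m \cdot e) \, e| \lesssim \sqrt{\delta v}+O(t).
\end{equation}

The failure of $b$ to have the algebraic form of a second fundamental form is measured by the triple
\[Z = \big( \bar{S}_{il} \, b_{ljk}, \ \ b_{ijk}-\bar{S}_{jl} \, b_{ilk}-\bar{S}_{kl} \, b_{ijl}, \ \ \bar{S}_{kl} \, (b_{ijl}-b_{jil}) \big).\]
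Note that $|Z| \lesssim |b|$. We define
\begin{align*}
F &= \frac{x^3}{1+x}, & Y &= |Db|^2+|b|^3+|Z|^{3/2}+F, \\
G &= X+\delta v+Y, & \Theta &= \delta \, |b|^2+\big| m \cdot D|b|^2 \big|.
\end{align*}
We use two kinds of error terms. The letter $\cN$ denotes any function which is $O(\sqrt{t} \, (v+t))$. Each of $b$, $h$, $Db$, $D\bar{S}$, $Z$, $x$, $\sqrt{X}$, and $\bar{P}m$ is $O(\sqrt{v}+t)$. So in a product containing at least two such factors, errors $O(t)$ in the factors contribute only $\cN$. The letter $\cE$ denotes any function with
\[|\cE| \lesssim v \, (x+|Db|+|b|^2)+|b| \, |Z|+\cN.\]

\begin{lemma}
\label{pointwise}
For each $\varepsilon>0$, the following statements hold:
\begin{itemize}
\item[(i)] $|\cE| \leq \varepsilon X+C_\varepsilon Y+\cN$.
\item[(ii)] $v-|b|^2=X+\cE$ and $|m|^2 \, (|b|^2-v) \lesssim Y+\cN$.
\item[(iii)] $b_{ijk} \, b_{jik}=\frac{1}{2}|b|^2+\cE$ and $|b \cdot h| \leq \varepsilon \, \delta v+C_\varepsilon (X+Y)+\cN$.
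\item[(iv)] $-W \cdot (H+a \, m \otimes m) \leq \frac{n-1}{2n} \, X+\cE$.
\item[(v)] $\Theta \lesssim (1+|m|) \, G+\cN$ and $\Theta \lesssim G+|m|^2 \min\{\delta,1\} \, v+\cN$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
We suppress terms of type $\cN$. By \eqref{size}, we may then use $v \lesssim X+|b|^2 \lesssim v \leq 1$.

(i) We have $Xx \leq \varepsilon X$ if $x \leq \varepsilon$, and $Xx \leq C_\varepsilon F$ otherwise. Similarly, $|b|^2 x \leq |b|^3+2F$ if $x \leq 1$, and $|b|^2x \lesssim F$ otherwise. The remaining terms are handled by Young's inequality.

(ii) Since $\E[P\xi \otimes P\xi]=I-\bar{S}-\Gamma+O(t)$, we have
\[X = v-|b|^2-(\bar{S}_{il}+\Gamma_{il}) \, b_{ijk} \, b_{ljk}.\]
This proves the first statement. It also shows that $|b|^2-v \lesssim |b|^2 \min\{x+|Db|,1\}$. The second statement follows, because $x^2 \min\{x+|Db|,1\} \lesssim F+|Db|^2$.

(iii) Take an orthonormal basis with $e_0=e$. If $\bar{S}$ is replaced by $e \otimes e$, the linear system $Z=0$ says that the only nonzero components of $b$ are $b_{ij0}=b_{i0j}$ with $i,j \geq 1$, and that these are symmetric in $i,j$. Since $|\bar{S}-e \otimes e| \lesssim v$, we can write $b=b^0+b^1$, where $b^0$ has this form and $|b^1| \lesssim |Z|+v \, |b|$. The first statement now follows from $b^0_{ijk} \, b^0_{jik}=\frac{1}{2}|b^0|^2$.

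The tensor $N \otimes S$ is totally symmetric. For $i,j \geq 1$, we have $\bar{S}_{j0}=0$, and so
\[h_{ij0} = \E[N_0 \, S_{ij}] = \bar{N}_0 \, \bar{S}_{ij}+\E \big[ \tilde{N}_0 \, (Q+b^1(P\xi))_{ij} \big].\]
Consequently, $|b \cdot h| \lesssim vx+\sqrt{\delta v} \, (\sqrt{X}+|b^1|)$. As $|b^1|^2=\cE$, the second statement follows from (i).

(iv) By \eqref{hessian}, the left hand side is at most $3\sigma_3+\cE$. If $v \leq (n+1)|b|^2$, then $\sigma_3 \leq \sigma_2^2=\cE$. Otherwise $v \leq \frac{n+1}{n}(v-|b|^2)$, and the Newton--Maclaurin inequality gives
\[3\sigma_3 \leq \frac{n-1}{n+1} \, \frac{v}{2} \leq \frac{n-1}{2n} \, X+\cE.\]

(v) Let $z=e \cdot \tilde{\xi}$. By \eqref{stein}, we have, up to $O(t)$,
\[\E[z \, e \cdot P\xi]=1-\lambda_0, \quad \E z^2=1-\lambda_0+\E[z \, e \cdot \tilde{N}], \quad \E[z^2|P\xi|^2]=n \, \E z^2+2(1-\lambda_0).\]
Hence $\E[z^2|P\xi|^2] \lesssim \delta+v+O(t)$. By \eqref{Db},
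\[D_e b = \E[z \, P\xi \otimes \tilde{S}]+\E[\tilde{S}e \otimes \tilde{S}]+O(t).\]
The second term is $\lesssim v$. In the first term, we substitute $\tilde{S}=Q-b(\tilde{N})+b(\tilde{\xi})+O(t)$. We estimate the contribution of $Q-b(\tilde{N})$ by the Cauchy--Schwarz inequality. For the contribution of $b(\tilde{\xi})$, we use that
\[\E[z \, (P\xi)_i \, \tilde{\xi}_l] = -\E[(\tilde{S}e)_i \, \tilde{\xi}_l+\tilde{S}_{il} \, z]+O(t),\]
which is $\lesssim |b+h|+O(t)$ by \eqref{DS}. Altogether,
\[|D_e b| \lesssim \sqrt{\delta X}+\delta \, |b|+v+O(\sqrt{tv}+t).\]
Together with \eqref{m} and (i), this implies
\[\Theta \lesssim G+|m| \, \big( |b|\sqrt{\delta X}+\delta \, |b|^2 \big).\]
The first statement follows, and so does the second if $\delta \leq 1$. If $\delta \geq 1$, we use $|m \cdot D|b|^2| \leq x^2+|Db|^2$ instead. \\

We next integrate over $M$. Define
\[\av{f} = t^{\frac{a}{2}-1} \int_M \rho^q \, f \, dp.\]
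For a vector field $V$, the divergence theorem gives
\begin{equation}
\label{div}
\av{D \cdot V+q \, m \cdot V}=0.
\end{equation}
Taking $V=fm$, we obtain
\begin{equation}
\label{parts}
\av{m \cdot Df+(q \, |m|^2+\delta-1) \, f}=\av{O(t) \, f}.
\end{equation}
By \eqref{heat}, we have $(t \, \partial_t-\frac{t}{2}\Delta)\rho^q=(-\frac{qa}{2}|m|^2+O(t)) \, \rho^q$. This implies
\begin{equation}
\label{evolution}
t \, \frac{d}{dt}\av{f}=\av{Lf+(\tfrac{a}{2}-1) \, f-a \, m \cdot Df-\tfrac{qa}{2} \, |m|^2 f+O(t) \, f}.
\end{equation}

\begin{lemma}
\label{identity}
Let $r=\Ric \cdot \bar{S}$ and $\hat{H}=H+a \, m \otimes m$. Then
\[\av{|D\bar{S}|^2+\tfrac{q}{2} \, v \, (\delta-1+a|m|^2)+t \, r \, \delta} = \av{\tfrac{1}{2}|b|^2+(1-a) \, (|\tr h|^2-W \cdot \hat{H})+\cE}.\]
\end{lemma}

\textbf{Proof.}
Put $\Phi=\rho^{-1}D(\rho\bar{S})=D\bar{S}+m \otimes \bar{S}$, and write $\Phi_{iik}=m_k+\beta_k$. In Euclidean space, minimality would give $\beta=0$. In general,
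\[\beta=-\E[P\xi]+\E[D \cdot S]+O(t^2)=O(t).\]
We need the leading term of $\beta \cdot e$. Let $f_1,\dots,f_n$ be an orthonormal basis of the range of $P$. Using \eqref{transport} in the proof of \eqref{stein} with $u=1$, and then for the field $\nu$, we find
\begin{align*}
\E[P\xi] \cdot e &= \frac{t}{2} \, \E \sum_i \Rm(\xi,f_i)e \cdot f_i+O(t^{3/2}), \\
\E[D \cdot S] \cdot e &= -\frac{t}{2} \, \E \Big[ (\nu \cdot e) \sum_i \Rm(\xi,f_i)\nu \cdot f_i+\Rm(\xi,\nu)\nu \cdot e \Big]+O(t^{3/2}).
\end{align*}
Since $\E|S-e \otimes e|^2 \leq 2v$, we may replace $\nu$ by $\pm e$ at a cost of $O(t\sqrt{v})$. Thus $\beta \cdot e=t \Ric(m,e)+\cN$. By \eqref{m}, we conclude that
\begin{equation}
\label{beta}
\beta \cdot m=t \, r \, |m|^2+\cN.
\end{equation}

Now let $V_i=\bar{S}_{jk} \, \Phi_{jik}-\bar{S}_{ik} \, \Phi_{jjk}$. Then
\[\rho^{-2} \, D \cdot (\rho^2V) = \Phi_{ijk} \, \Phi_{jik}-|m+\beta|^2+t \, \bar{S}_{jk} \, (\nabla_i\nabla_j-\nabla_j\nabla_i)\bar{S}_{ik}.\]
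The last term equals $t \Ric(e,e)+O(tv)=t \, r+\cN$. Hence \eqref{div} gives
\[\av{\Phi_{ijk} \, \Phi_{jik}}=\av{|m|^2+2\beta \cdot m-t \, r+(1-a) \, m \cdot V+\cN}.\]
Applying \eqref{div} to the vector fields $\bar{S}m$ and $\bar{S}^2m$, we obtain
\begin{align*}
0 &= \av{H \cdot \bar{S}+m \cdot (m+\beta)+a \, m \cdot \bar{S}m}, \\
0 &= \av{H \cdot \bar{S}^2+m \cdot V+2 \, \bar{S}m \cdot (m+\beta)-(1-a) \, |\bar{S}m|^2}.
\end{align*}
The difference of these identities reads
\[\av{m \cdot V}=\av{\Pi \cdot \hat{H}+|\bar{P}m|^2-\beta \cdot m+\cN}.\]
On the other hand, $|\Phi|^2=|D\bar{S}|^2+|m|^2-m \cdot Dv-|m|^2v$. Applying \eqref{div} to $vm$ gives
\[\av{|\Phi|^2}=\av{|D\bar{S}|^2+|m|^2+v \tr\hat{H}}.\]
We combine these formulas and insert $\Pi=\frac{v}{2}I-W$. The result is
\begin{align*}
&\av{|\Phi|^2-\Phi_{ijk} \, \Phi_{jik}} \\
&= \av{|D\bar{S}|^2+\tfrac{q}{2} \, v \tr\hat{H}+(1-a) \, (W \cdot \hat{H}-|\tr h|^2)+t \, r-q \, \beta \cdot m+\cN}.
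\end{align*}
By \eqref{beta} and \eqref{parts}, we have $\av{t \, r-q \, \beta \cdot m}=\av{t \, r \, \delta+\cN}$, since $t \, m \cdot Dr=\cN$. Finally, the left hand side depends only on the part of $\Phi$ which is skew in the first two indices. As $N \otimes S$ is symmetric, \eqref{DS} allows us to replace $\Phi$ by $b$ there, with an error $\cN$. The assertion now follows from Lemma \ref{pointwise}(iii). \\

\begin{lemma}
\label{monotonicity}
We have
\begin{align*}
t \, \frac{d}{dt}\av{v}+\frac{1}{4n}\av{X}+\kappa \av{t\delta} &\lesssim \av{Y+\cN}, \\
\av{\delta v} &\lesssim \av{X+Y+a\Theta+\kappa_- \, t\delta+\cN}.
\end{align*}
\end{lemma}

\textbf{Proof.}
By \eqref{heat}, $Lv=|D\bar{S}|^2+\cN$. Using \eqref{evolution}, \eqref{parts}, and Lemma \ref{identity}, we compute
\begin{align*}
t \, \frac{d}{dt}\av{v} &= \av{|D\bar{S}|^2+v \, (a\delta-1-\tfrac{a}{2}+\tfrac{qa}{2}|m|^2)+\cN} \\
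&= \av{\tfrac{1}{2}(|b|^2-v)-(1-a) \, (\tfrac{1}{2}\delta v-|\tr h|^2+W \cdot \hat{H})-t \, r \, \delta+\cE}.
\end{align*}
By \eqref{h} and parts (ii) and (iv) of Lemma \ref{pointwise}, this is at most $\av{-\frac{1}{2n}X-\kappa \, t\delta+\cE}$. Part (i) now gives the first inequality.

For the second, we insert $D\bar{S}=b+h+O(t)$ into Lemma \ref{identity} and use Lemma \ref{pointwise}(iv). This yields
\begin{align*}
\av{\tfrac{q}{2}\delta v+|h|^2-(1-a)|\tr h|^2} &\leq \av{\tfrac{q}{2}(v-|b|^2)+\tfrac{qa}{2}|m|^2(|b|^2-v)-2 \, b \cdot h} \\
&\quad + \av{\tfrac{a}{2}(1-q|m|^2) \, |b|^2+\tfrac{1}{2}X+\kappa_- \, t\delta+\cE}.
\end{align*}
Since $|\tr h|^2 \leq (n+1)|h|^2$ and $|\tr h|^2 \leq \frac{1}{2}\delta v$, the left hand side is at least $\frac{1}{2(n+1)}\av{\delta v}$. By \eqref{parts}, we have $\av{(1-q|m|^2)|b|^2} \leq \av{\Theta+\cN}$. Parts (i)--(iii) of Lemma \ref{pointwise} control the remaining terms. \\

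Let $U(t)=\av{t}=t^{a/2}\int_M \rho^q$. The next lemma is the only place where embeddedness is used.

\begin{lemma}
\label{initial}
For fixed $\Sigma$, the function $t^{-1/2}\av{G}$ is bounded as $t \to 0$, and
\[\limsup_{t \to 0} U(t) \lesssim |\Sigma|, \qquad \limsup_{t \to 0} \av{v+|b|^2} \lesssim \int_\Sigma |A|^2.\]
\end{lemma}

\textbf{Proof.}
The points $p$ with $d(p,\Sigma) \geq t^{1/3}$ contribute exponentially small amounts. For any other point, let $y_0 \in \Sigma$ be the nearest point, and let $s=d(p,y_0)/\sqrt{t}$. We write $O_\Sigma(f)$ for a quantity bounded by $f$ times a polynomial in $s$ whose coefficients may depend on $\Sigma$. For functions of $y$, this bound is meant in each $L^l$ norm with respect to $\E$.

Since $\Sigma$ is compact and embedded, it consists of a single smooth graph in a ball of fixed radius around $y_0$. Let $\eta$ be the component of $\xi$ tangent to $\Sigma$ at $y_0$. By Laplace's method,
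\[\rho=(2\pi)^{n/2} \, t^{-1/2} \, e^{-s^2/2} \, (1+O_\Sigma(\sqrt{t})),\]
and the moments of $\eta$ are those of a standard Gaussian up to $O_\Sigma(\sqrt{t})$. By Taylor's formula, $P\xi$ and $\tilde{\xi}$ both equal $\eta+O_\Sigma(\sqrt{t})$, and
\[S=S(y_0)+\sqrt{t} \, B(\eta)+O_\Sigma(t), \qquad B_{ijk}=(A_{ij} \, \nu_k+A_{ik} \, \nu_j)(y_0).\]
It follows that $b=\sqrt{t} \, B+O_\Sigma(t)$ and $v=2t \, |A(y_0)|^2+O_\Sigma(t^{3/2})$, while $\delta$ and $\sqrt{X}$ are $O_\Sigma(t)$. Since $A$ is symmetric, $Z=O_\Sigma(t)$. Since the third moments of a Gaussian vanish, \eqref{Db} gives $Db=O_\Sigma(t)$. Thus $G=O_\Sigma(t^{3/2})$. Integrating in Fermi coordinates proves the lemma. \\

We now integrate in $t$ as well. Set
\[[f]=\int_0^T \av{f} \, \frac{dt}{t}, \qquad U^*=\sup_{t \leq T} U(t), \qquad J=\sup_{t \leq T}\av{|b|^2}+\big[ |Db|^2 \big].\]
By Lemma \ref{initial}, the numbers $[G]$, $U^*$, and $J$ are finite. We write $\cR$ for any quantity of the form $[\,|\cN|\,]+K\sqrt{T} \, U^*$.

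\begin{lemma}
\label{errors}
We have $\av{O(t^{3/2})} \leq K\sqrt{t} \, U(t)$ and $\cR \leq \varepsilon \, [G]+C_\varepsilon K\sqrt{T} \, U^*$. Moreover,
\[[\Theta] \lesssim a^{-3/4} \, ([G]+J)+\cR.\]
\end{lemma}

\textbf{Proof.}
Let primes denote quantities evaluated at $(p,2t)$. Since $k_{2t}=2^{-\frac{n+1}{2}}e^{\varphi/(2t)}k_t$, we have
\begin{equation}
\label{compare}
\rho \, O(1) \leq K\rho', \qquad \rho \, e^{|m|^2/4} \lesssim \rho', \qquad \rho \, \E f \lesssim \rho' \, \E'f \quad \text{for } f \geq 0.
\end{equation}
The second inequality uses Jensen's inequality. We also have
\[k_{2t}(p,y) \leq K+K\int_M k_t(p,z) \, k_t(z,y) \, dz.\]
This is clear if $d(p,y) \geq r_0/2$. Otherwise, it suffices to integrate over the ball of radius $\sqrt{t}$ around the midpoint of $p$ and $y$. Since $K^{-1} \leq \int_M k_t(p,z) \, dz \leq K$, it follows that $\|\rho'\|_{L^q} \leq K|\Sigma|+K\|\rho\|_{L^q} \leq K\|\rho\|_{L^q}$. Together with \eqref{compare}, this proves the first statement. By \eqref{size} and $v \leq 1$, we have $v^{3/2} \lesssim G+O(t^{3/2})$. Young's inequality then gives $|\cN| \leq \varepsilon G+C_\varepsilon \, O(t^{3/2})$, which proves the second statement.

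To estimate $\Theta$, we distinguish two cases. \\

\textbf{Case 1:} Assume that $t \leq T/2$. Where $|m| \leq a^{-3/4}$, Lemma \ref{pointwise}(v) gives $\Theta \lesssim a^{-3/4}G+\cN$. At all other points, $a|m|^2 \geq |m|^{2/3}$, so \eqref{compare} implies $\rho^a|m|^2 \lesssim (\rho')^a$. Since $\xi=\sqrt{2} \, \xi'$, we have
\[\delta \leq 2 \, \E|N'-\E'N'|^2, \qquad v \leq \E|S-\E'S|^2 \leq 2 \, \E|Q'|^2+|b'|^2 \, \E|P\xi|^2.\]
Using \eqref{compare} again, we deduce that
\[\rho \min\{\delta,1\} \, v \lesssim \rho' \, (X'+\delta'|b'|^2+Kt \, |b'|^2) \lesssim \rho' \, (G'+\cN').\]
By Lemma \ref{pointwise}(v), we have $\rho^q \, \Theta \lesssim \rho^q(G+\cN)+(\rho')^q(G'+\cN')$ at these points. Since $2t \leq T$, integration gives the required bound. \\

\textbf{Case 2:} Assume that $T/2 \leq t \leq T$. We have $|m \cdot D|b|^2| \leq \frac{1}{2}x^2+2|Db|^2$. Hence \eqref{parts} with $f=|b|^2$ gives $\av{x^2} \lesssim \av{|b|^2+|Db|^2+\cN}$. Consequently, $\av{\Theta} \lesssim J+\av{G+\cN}$, and we integrate over $[T/2,T]$. \\

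\begin{lemma}
\label{curvature}
We have
\[J \lesssim \int_\Sigma |A|^2+a \, [\Theta]+\cR, \qquad [Y] \lesssim J+\big( J \, [\delta v] \big)^{1/2}+\cR.\]
\end{lemma}

\textbf{Proof.}
By \eqref{heat}, $L|b|^2=|b|^2-|Db|^2+\cN$. Hence \eqref{evolution} and \eqref{parts} give
\[t \, \frac{d}{dt}\av{|b|^2}=\av{-|Db|^2+\tfrac{a}{2} \, (\delta \, |b|^2-m \cdot D|b|^2)+\cN}.\]
The first inequality follows by integration, using Lemma \ref{initial}. It remains to estimate the terms $|b|^3$, $F$, and $|Z|^{3/2}$ in $Y$.

We have $L|b|^3 \geq \frac{3}{2}|b|^3-3|b| \, |Db|^2+\cN$. By \eqref{evolution} and \eqref{parts},
\[t \, \frac{d}{dt}\av{|b|^3} \geq \av{\tfrac{1-a}{2} \, |b|^3-3|b| \, |Db|^2+\cN}.\]
Since $|b| \lesssim 1+O(t)$, we have $|b|^3 \lesssim |b|^2+O(t^3)$. Integrating over $(0,T]$, we obtain $[\,|b|^3\,] \lesssim J+\cR$.

Next, we apply \eqref{div} to the Lipschitz vector field $\psi(x) \, |b|^2 \, m$, where $\psi(x)=\frac{x}{1+x}$. Since $0 \leq x\psi' \leq \psi$ and $H \geq -I+O(t)$, this gives
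\[\av{F} \lesssim \av{\psi \, |b|^2+\psi \, x \, |Db|+\cN}.\]
If $|b|^2 \leq \varepsilon x^2$, then $\psi|b|^2 \leq \varepsilon F$. Otherwise, $\psi|b|^2 \leq \varepsilon^{-1/2}|b|^3$. Moreover, $\psi x|Db| \leq \varepsilon F+C_\varepsilon|Db|^2$. Therefore $[F] \lesssim J+\cR$.

Finally, $Z$ is linear in $b$ and affine in $\bar{S}$. By \eqref{heat},
\[|LZ-\tfrac{1}{2}Z| \lesssim |D\bar{S}| \, |Db|+O(t).\]
Let $w=(|Z|^2+\mu^2)^{1/2}$, where $\mu>0$, and let $f=w^{3/2}$. By convexity, $Lw-\frac{1}{2}w \lesssim |D\bar{S}| \, |Db|+O(t)$. Furthermore,
\[Lf=\tfrac{3}{2} \, w^{1/2}Lw-\tfrac{3}{8} \, w^{-1/2}|Dw|^2, \qquad -a \, m \cdot Df \leq \tfrac{3}{8} \, w^{-1/2}|Dw|^2+\tfrac{3}{2} \, a^2|m|^2f.\]
Since $a \leq \frac{1}{4}$, we have $3a^2 \leq qa$ and $\frac{3}{4}+\frac{a}{2}-1 \leq -\frac{1}{8}$. So \eqref{evolution} gives
\[t \, \frac{d}{dt}\av{f}+\frac{1}{8}\av{f} \lesssim \av{w^{1/2} \, (|D\bar{S}| \, |Db|+O(t))+O(t) \, f}.\]
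We integrate over $[t_0,T]$, let $\mu \to 0$, and then let $t_0 \to 0$. The boundary term at $t_0$ vanishes in the limit by Lemma \ref{initial}. We have $|Z|^{1/2} \, O(t) \leq \varepsilon|Z|^{3/2}+C_\varepsilon \, O(t^{3/2})$ and, by \eqref{DS} and \eqref{h},
\[|Z|^{1/2} \, |D\bar{S}| \, |Db| \lesssim |b|^3+|Db|^2+\sqrt{\delta v} \, |Db|+\cN.\]
Thus $[\,|Z|^{3/2}\,] \lesssim J+(J \, [\delta v])^{1/2}+\cR$, as required. \\

We are now in a position to choose $a$. Put $\mathcal{A}=\int_\Sigma |A|^2+\kappa_- \, [t\delta]$. Lemmas \ref{monotonicity} and \ref{initial} give
\begin{align*}
\sup_{t \leq T}\av{v}+[X]+\kappa_+ \, [t\delta] &\lesssim \mathcal{A}+[Y]+\cR, \\
[\delta v] &\lesssim \mathcal{A}+[X]+[Y]+a \, [\Theta]+\cR.
\end{align*}
We insert Lemma \ref{curvature}, absorb the factor $[\delta v]^{1/2}$ by Young's inequality, and then apply Lemma \ref{errors}. This yields
\begin{align*}
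\sup_{t \leq T}\av{v}+[G]+J+\kappa_+ \, [t\delta] &\lesssim \mathcal{A}+a \, [\Theta]+\cR \\
&\lesssim \mathcal{A}+(a^{1/4}+\varepsilon) \, ([G]+J)+C_\varepsilon K\sqrt{T} \, U^*.
\end{align*}
The implicit constants depend only on $n$. We may therefore fix $a$ and $\varepsilon$, depending only on $n$, so that the middle term is absorbed. We arrive at
\begin{equation}
\label{final}
\sup_{t \leq T}\av{v}+\kappa_+ \, [t\delta] \lesssim \int_\Sigma |A|^2+\kappa_- \, [t\delta]+K\sqrt{T} \, U^*.
\end{equation}
On the other hand, \eqref{evolution} and \eqref{parts} with $f=t$ show that
\begin{equation}
\label{growth}
\Big| t \, \frac{dU}{dt}-\frac{a}{2} \av{t\delta} \Big| \leq K\sqrt{t} \, U.
\end{equation}

Suppose now that $\kappa>0$. By \eqref{growth}, \eqref{final}, and Lemma \ref{initial},
\[U^* \leq K\int_\Sigma (1+|A|^2)+K\sqrt{T} \, U^*.\]
We fix $T$, depending only on $M$, so that the last term is at most $\frac{1}{2}U^*$. Since $\int_M \rho \geq K^{-1}|\Sigma|$, H\"older's inequality gives $|\Sigma|^{1+a} \leq KT^{-a/2} \, U(T)$. This proves Theorem \ref{main}.

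\section{Proofs of Theorems \ref{genus} and \ref{limit}}

\label{applications}

We begin with Theorem \ref{genus}. The Gauss equation and the Gauss--Bonnet theorem give $\int_\Sigma |A|^2 \leq K|\Sigma|+8\pi g$. By Theorem \ref{main}, we have $|\Sigma|^{1+a} \leq K \, (|\Sigma|+g)$. The assertion follows with $\theta=\frac{1}{1+a(2)}$.

To see that $\theta$ cannot be smaller than $\frac{1}{2}$, consider Lawson's surface $\xi_{k-1,k-1} \subset S^3$, which has genus $(k-1)^2$. By \cite{Lawson}, it consists of $2k^2$ congruent disks. One of them lies in the tetrahedron
\[\big\{ (e^{i\alpha_1}\cos s,\, e^{i\alpha_2}\sin s) : 0 \leq s \leq \tfrac{\pi}{2}, \ 0 \leq \alpha_1,\alpha_2 \leq \tfrac{\pi}{k} \big\}\]
and is bounded by the four edges on which $\alpha_1,\alpha_2 \in \{0,\frac{\pi}{k}\}$. The integral of the form $\alpha_1\alpha_2\sin^2(2s) \, ds$ over this boundary has size comparable to $k^{-2}$, while its differential has norm $\lesssim k^{-1}$ in the tetrahedron. By Stokes' theorem, each disk has area $\gtrsim k^{-1}$. Hence the surface has area $\gtrsim k$. \\

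We now prove Theorem \ref{limit}. The monotonicity formula shows that $|\Sigma \cap B_R(p)| \leq K \, |\Sigma| \, R^n$ for all $p$ and $R$. Hence $\rho \leq K \, |\Sigma| \, t^{-1/2}$ and $U^* \leq K|\Sigma|^q$. As $a$ is now fixed, \eqref{growth} gives $[t\delta] \leq K|\Sigma|^q$. By \eqref{final}, we therefore have
\[t^{\frac{a}{2}-1}\int_M \rho^q \, v \leq K \, \Big( |\Sigma|^q+\int_\Sigma |A|^2 \Big)\]
for all $t \leq T$. Since $v \leq 1$, H\"older's inequality shows that the hypersurfaces $\Sigma_j$ satisfy
\[|\Sigma_j|^{-1}\int_M \rho \, v \leq \Lambda \, t^{\frac{2-a}{2q}},\]
where $\Lambda$ is independent of $j$ and $t$.

Consider a limit of the normalized varifolds, and let $\mu$ be its weight measure. The definitions of $\rho$ and $v$ make sense for this limit. For fixed $t$, the last inequality passes to the limit, so $\int_M \rho \, v \to 0$ as $t \to 0$. Let $w(y)$ be the variance of $\nu \otimes \nu$ under the conditional measure of the limit varifold at $y$. The total variance is at least the mean of the conditional variances, so $v \geq \E w$. Thus $\int w \, d\mu \leq K\int_M \rho \, v$ for all $t \leq T$. It follows that $w=0$ almost everywhere with respect to $\mu$. In other words, almost every conditional measure is a Dirac mass, which proves Theorem \ref{limit}.

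\end{document}
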